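\documentclass{amsbook}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\thesection}{\thechapter.\arabic{section}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ZZ}{\mathbb{Z}}

\begin{document}
\frontmatter
\title{A Converse to the Lefschetz Fixed Point Theorem for Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\chapter*{Abstract}
A self-map of a closed manifold of dimension at least three can be deformed to have no fixed points exactly when its Reidemeister trace vanishes. This is false on every surface of negative Euler characteristic.

We define a secondary invariant, a signed count indexed by pairs of twisted loops with a common base point. We show that this invariant and the Reidemeister trace together form a complete obstruction to removing the fixed points of any self-map of a compact orientable surface. No higher obstructions occur.

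The proof assigns a point on the circle at infinity to each lift of the map and interprets the new invariant as a linking number of these points. As applications we settle the problem for all maps that factor through a circle, and we give a decision algorithm for maps that fix no nontrivial conjugacy class.

\tableofcontents

\chapter*{Introduction}

A self-map $f$ of a compact manifold with nonzero Lefschetz number has a fixed point. To obtain a converse one replaces the Lefschetz number by the Reidemeister trace $R(f)$, which records the index of each fixed point class separately.

\begin{introthm}[Wecken \cite{Wecken}]\label{A}
A self-map $f$ of a closed manifold of dimension at least three is homotopic to a map with no fixed points if and only if $R(f)=0$.
\end{introthm}

Ponto \cite{Ponto} showed that $R(f)$ is a trace in a bicategory with shadows and identified it with the obstruction of Klein and Williams \cite{KW}. This gives a conceptual proof of Theorem \ref{A} and of its fiberwise version. The argument needs the hypothesis on the dimension, and so does the theorem. Surfaces of nonnegative Euler characteristic are known to satisfy its conclusion, but no others do.

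\begin{introthm}[Jiang \cite{JiangI,JiangII}]
Every compact connected surface of negative Euler characteristic has a self-map $f$ with $R(f)=0$ that is not homotopic to a map with no fixed points.
\end{introthm}

This leaves the question of what should replace the Reidemeister trace in dimension two. Fadell and Husseini \cite{FH} and Jiang \cite{JiangI,JiangII} translated the question into an equation in a pure braid group of the surface. The unknowns range over a free group of infinite rank, so the translation is a restatement of the problem more than a way to solve it. Complete answers are known in special cases. For homeomorphisms of closed surfaces $R(f)$ is enough, by work of Ivanov \cite{Ivanov} and Jiang and Guo \cite{JG}. For the pair of pants Kelly \cite{Kelly} found a formula for the least number of fixed points.

The difficulty is that the Whitney trick fails. Cancelling two fixed points can create new ones in other classes, and cancelling those can create more. One would expect an infinite sequence of obstructions, and even their vanishing need not make the process stop. We show that there is only one further obstruction, and that it lies in a free abelian group.

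When $R(f)=0$ the displacement of $f$ can be corrected to a nowhere zero vector field on a model of the twisted loop space. We call such a field $v$ a framing. For each framing we count, with signs, the points where $v$ directs two twisted loops exactly away from each other. The result is a class $R_2(f,v)$, and the \emph{secondary Reidemeister trace} $R_2(f)$ is the set of these classes. It has a single element if $f$ fixes no nontrivial conjugacy class of the fundamental group. For a surface with boundary we define $R_2(f)$ by passing to the double. Our main result is the following.

\begin{introthm}\label{C}
Let $S$ be a compact connected orientable surface of negative Euler characteristic. A map $f\colon S\to S$ is homotopic to a map with no fixed points if and only if $R(f)=0$ and $0\in R_2(f)$.
\end{introthm}

The criterion has a geometric form that is easy to apply. Suppose $S$ is closed, $f$ is not a homotopy equivalence, and $R(f)=0$. Then each deck transformation $\alpha$ determines a point $\xi_\alpha$ on the circle at infinity, up to a choice between at most two points. For $\alpha\neq\beta$ join $\xi_\alpha$ to the attracting fixed point of $\alpha^{-1}\beta$, and join $\xi_\beta$ to the repelling fixed point. The map can be freed of fixed points exactly when the choices can be made so that these two geodesics never cross. The precise statement is Theorem \ref{main}.

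The next two results are consequences of this description. In both, $S$ is as in Theorem \ref{C}.

\begin{introthm}\label{D}
Give $S$ a hyperbolic metric with geodesic boundary. Let $c$ be a closed geodesic, let $u\in H^1(S;\ZZ)$, and let $f$ be the composite of $u\colon S\to S^1$ with $c\colon S^1\to S$. Then $f$ is homotopic to a map with no fixed points if and only if $u(c)=1$ and, at every self-crossing of $c$, the class $u$ vanishes on one of the two loops into which $c$ is divided.
\end{introthm}

For example, a figure eight on whose loops $u$ takes the values $2$ and $-1$ gives a map whose fixed points cannot be removed. The composite in the other order is homotopic to a rotation of the circle. Traces are invariant under cyclic permutation \cite{Ponto}, so no trace can detect this example. The failure of commutativity for least numbers of fixed points was observed by Jiang \cite{JiangC}, and Kelly's examples in \cite{Kelly} include maps that factor through a circle.

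\begin{introthm}\label{E}
There is an algorithm which, given a map $f\colon S\to S$ that fixes no nontrivial conjugacy class of $\pi_1S$, decides whether $f$ is homotopic to a map with no fixed points.
\end{introthm}

We do not know if the hypothesis in Theorem \ref{E} can be removed. We also do not treat nonorientable surfaces, and we do not compute the least number of fixed points when it is positive.

Several of the ideas we use have precedents. The definition of $R_2$ is analogous to the secondary intersection invariants of surfaces in $4$-manifolds \cite{Matsumoto,ST}. Abelian equations derived from the braid equation were used for root problems in \cite{GKZ}. The study of fixed point classes through the circle at infinity goes back to Nielsen, and the relation between indices and attracting ends is developed for free groups in \cite{GJLL,ZZ}. Our construction of the points $\xi_\alpha$ adapts the oriented graph argument of Goldstein and Turner \cite{GT}.

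In Chapter \ref{ch1} we define $R_2(f)$ and check that it is an obstruction. In Chapter \ref{ch2} we construct the points $\xi_\alpha$ and compute $R_2$ as a linking number. Chapter \ref{ch3} explains why a condition on pairs is enough: it forces a certain relation, defined along each leaf of a geodesic lamination, to have no cycles. In Chapter \ref{ch4} we use this relation to build a map with no fixed points, and we prove Theorems \ref{C}, \ref{D} and \ref{E}.

\mainmatter

\chapter{The Reidemeister trace and a secondary invariant}\label{ch1}

In this chapter we describe the Reidemeister trace as the obstruction to finding a vector field. When the field exists we use it to define the secondary invariant.

Until Section \ref{bdry} the surface $S=\Gamma\backslash\HH$ is closed, oriented and hyperbolic. Each $\gamma\neq1$ in $\Gamma$ has an attracting fixed point $\gamma^+$ and a repelling fixed point $\gamma^-$ in $\partial\HH$. Two elements with a common fixed point are powers of a single element. For $z\in\partial\HH$ let $w^z(x)$ be the unit vector at $x$ pointing to $z$. If $v,v'$ are unit vectors at the same point, $v/v'\in S^1$ is the rotation taking $v'$ to $v$.

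\section{Twisted loops and framings}

Choose a lift $F\colon\HH\to\HH$ of $f$, and define $\phi\colon\Gamma\to\Gamma$ by $F(gx)=\phi(g)F(x)$. The maps homotopic to $f$ are exactly those with a lift satisfying the same identity. The image of $x$ in $S$ is fixed exactly when $Fx=\alpha x$ for some $\alpha\in\Gamma$. We think of the points $\alpha x$ as moving punctures that $Fx$ must avoid.

Let $X$ be the set $\Gamma$ with the action $g\cdot\alpha=\phi(g)\alpha g^{-1}$. The stabilizer $\Gamma_\alpha$ consists of the elements $c$ with $\phi(c)=\alpha c\alpha^{-1}$. The quotient
\[\Lambda=\Gamma\backslash(X\times\HH)\]
by the diagonal action is a covering space of $S$. It is homotopy equivalent to the twisted loop space $\Lambda^fS$ of \cite{Ponto}. The \emph{displacement}
\[\delta(\alpha,x)=d(\alpha x,Fx)\]
is a proper function on $\Lambda$. Where $\delta>0$, let $V_\alpha(x)$ be the unit vector at $x$ pointing to $\alpha^{-1}Fx$. The singularities of the field $V$ on $\Lambda$ correspond to the fixed points of $f$. Summing their indices on each component gives the Reidemeister trace $R(f)\in H_0(\Lambda)$.

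\begin{definition}
A \emph{framing} is a continuous unit vector field $v$ on $\Lambda$ such that $\angle(v,V)\to0$ as $\delta\to\infty$. We write it as an equivariant family of fields $v_\alpha$ on $\HH$.
\end{definition}

The singularities of $V$ lie in a compact set, and on a connected surface the index sum is the only obstruction to removing them by a compactly supported change. So a framing exists if and only if $R(f)=0$. A homotopy of $f$ moves $F$ a bounded distance, so it does not change the set of framings.

\section{The secondary Reidemeister trace}

For $\alpha\neq\beta$ let $e_{\alpha\beta}(x)$ be the unit vector at $x$ pointing to $\alpha^{-1}\beta x$. This is the direction from $\alpha x$ to $\beta x$, translated back to $x$. The following estimate will be used several times.

\begin{lemma}\label{repel}
Let $v_\alpha,v_\beta$ be unit vectors at $x$. Suppose $\angle(v_\alpha,V_\alpha)<\pi/4$ if $\delta(\alpha,x)>r$, and similarly for $\beta$. If $\angle(v_\alpha,e_{\alpha\beta})$ and $\angle(v_\beta,e_{\beta\alpha})$ are both at least $3\pi/4$, then $\delta(\alpha,x)\le r$ and $\delta(\beta,x)\le r$.
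\end{lemma}

\begin{proof}
Say $\delta(\alpha,x)\ge\delta(\beta,x)$. In the triangle with vertices $\alpha x,\beta x,Fx$ the angle at $\alpha x$ is then acute, so $\angle(V_\alpha,e_{\alpha\beta})<\pi/2$. If $\delta(\alpha,x)>r$ this gives $\angle(v_\alpha,e_{\alpha\beta})<3\pi/4$.
\end{proof}

Let $\Lambda_2$ be the oriented surface $\Gamma\backslash\{(\alpha,\beta,x)\mid\alpha\neq\beta\}$. A framing defines a map
\[(v_\alpha/e_{\alpha\beta},\,v_\beta/e_{\beta\alpha})\colon\Lambda_2\to S^1\times S^1.\]
By Lemma \ref{repel} the preimage of $(-1,-1)$ is compact.

\begin{definition}
Let $R_2(f,v)\in H_0(\Lambda_2)$ be the class whose coefficient on each component is the local degree of this map at $(-1,-1)$. The \emph{secondary Reidemeister trace} $R_2(f)$ is the set of the classes $R_2(f,v)$, as $v$ ranges over the framings.
\end{definition}

The same lemma shows that $R_2(f,v)$ is unchanged by a homotopy of $v$ along which $\angle(v,V)$ tends to zero uniformly. The set $R_2(f)$ depends only on the homotopy class of $f$.

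\begin{prop}\label{necessary}
If $f$ is homotopic to a map with no fixed points, then $R(f)=0$ and $0\in R_2(f)$.
\end{prop}

\begin{proof}
We may assume $f$ has no fixed points, so that $V$ is a framing. At a preimage of $(-1,-1)$ the point $\alpha x$ would lie strictly between $\beta x$ and $Fx$, and $\beta x$ would lie strictly between $\alpha x$ and $Fx$. So the preimage is empty.
\end{proof}

\chapter{Framings and the circle at infinity}\label{ch2}

In this chapter we replace a framing by a collection of points on the circle at infinity, and we show that the secondary invariant is a linking number of these points.

We assume in this chapter and the next that $\phi$ is not surjective. A proper subgroup of finite index in $\Gamma$ has larger first Betti number than $\Gamma$, so $\Pi=\phi(\Gamma)$ has infinite index. It is therefore a finitely generated free group.

\section{Systems of ends}

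\begin{definition}
A \emph{system of ends} for $f$ is a family of points $\xi_\alpha\in\partial\HH$, for $\alpha\in X$, such that $\xi_{g\cdot\alpha}=g\xi_\alpha$ and the fields $w^{\xi_\alpha}$ form a framing.
\end{definition}

\begin{prop}\label{ends}
If $R(f)=0$ then $f$ has a system of ends. It can be chosen so that $\alpha\xi_\alpha$ lies in the limit set of $\Pi$ for every $\alpha$.
\end{prop}

\begin{proof}
Let $G$ be a finite graph with fundamental group $\Pi$ and universal cover $T$. We may assume $F=jq$, where $q\colon\HH\to T$ and $j\colon T\to\HH$ are Lipschitz, $q(gx)=\phi(g)q(x)$, and $j$ is $\Pi$-equivariant. Finitely generated subgroups of $\Gamma$ are quasiconvex, so $j$ is a quasi-isometric embedding and extends to the ends of $T$.

The composite $qj$ covers a self-map of $G$. Deform it to a map $k$ with finitely many fixed points, none of them a vertex, and let $K$ be the lift of $k$ at bounded distance from $qj$. By commutativity of the Reidemeister trace \cite[I.5.2]{JiangL}, \cite{Ponto} we have $R(k)=0$.

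Form the covering $Q=\Pi\backslash(\Pi\times T)$ of $G$ in the same way as $\Lambda$. Call $(h,t)$ a \emph{zero} if $h^{-1}Kt=t$. There are finitely many zeros in $Q$, and we add them as vertices. Orient each edge so that at $(h,t)$ it points toward $h^{-1}Kt$. A vertex that is not a zero has exactly one outgoing edge. A zero with $o$ outgoing edges has fixed point index $1-o$.

In each component of $Q$ that contains a zero, choose a finite connected full subgraph $Y$ containing all of its zeros. If $e$ edges point out of $Y$, then summing $1-o$ over the vertices of $Y$ gives $\chi(Y)-e$. This sum is a coefficient of $R(k)$, so it is zero. There are two possibilities. Either $Y$ is a tree and $e=1$, and we reorient $Y$ toward the edge that leaves it. Or $Y$ has a single cycle and $e=0$, and we orient the cycle coherently and orient the rest of $Y$ toward it.

Now every vertex of $Q$ has exactly one outgoing edge. So all edges of $\{h\}\times T$ point toward one end $\zeta_h$ of $T$, and $\zeta_h$ depends equivariantly on $h$. Define
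\[\xi_\alpha=\alpha^{-1}j(\zeta_{\phi(\alpha)}).\]
Since $\phi(g\cdot\alpha)=\phi(g)\cdot\phi(\alpha)$, we have $\xi_{g\cdot\alpha}=g\xi_\alpha$.

It remains to bound $\delta(\alpha,x)$ when $\angle(w^{\xi_\alpha}(x),V_\alpha(x))\ge\theta>0$. Put $h=\phi(\alpha)$ and $t=q(x)$. The angle condition says that $\alpha x$ is within bounded distance of the ray from $Fx=j(t)$ to $j(\zeta_h)$. So it is within bounded distance of $j(t')$ for some $t'$ on the ray $[t,\zeta_h)$. Applying $q\alpha^{-1}$ shows that $d(t,h^{-1}Kt')$ is bounded. All of these bounds depend only on $\theta$.

Suppose $d(t,t')$ is large. Then $d(t',h^{-1}Kt')$ is large, so $(h,t')$ lies outside the finitely many graphs $Y$. Hence the direction from $t'$ to $h^{-1}Kt'$ is the direction of $\zeta_h$. But it is also the direction of $t$, which is impossible. So $d(t,t')$ is bounded, and therefore so is $d(\alpha x,Fx)$.
\end{proof}

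Suppose a system of ends $\xi$ exists. Then $\Gamma_\alpha$ fixes $\xi_\alpha$, so it is trivial or infinite cyclic, and the components of $\Lambda$ are planes and annuli. Put
\[\Xi_\alpha=\{\xi_\alpha\}\ \text{ if }\Gamma_\alpha=1,\qquad \Xi_\alpha=\{c^+,c^-\}\ \text{ if }\Gamma_\alpha=\langle c\rangle.\]

\begin{lemma}\label{allsystems}
The systems of ends are exactly the equivariant choices $\xi'_\alpha\in\Xi_\alpha$ that agree with $\xi$ outside finitely many orbits.
\end{lemma}

\begin{proof}
If $\xi'_\alpha\neq\xi_\alpha$, the two fields are opposite along the geodesic joining these points. If both families are framings, the union of all such geodesics has relatively compact image in $\Lambda$. So it meets only finitely many components, and none of them is a plane. Conversely, the angle between $w^{c^+}$ and $w^{c^-}$ tends to zero at both ends of the annulus $\langle c\rangle\backslash\HH$.
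\end{proof}

\begin{lemma}\label{degenerate}
Let $\alpha\neq\beta$, $\gamma=\alpha^{-1}\beta$, $\xi\in\Xi_\alpha$ and $\xi'\in\Xi_\beta$. If $\{\gamma^+,\xi\}$ meets $\{\gamma^-,\xi'\}$, then $\Xi_\alpha\cup\Xi_\beta\subset\{\gamma^+,\gamma^-\}$.
\end{lemma}

\begin{proof}
It is enough to show that $\gamma$ fixes $\xi$ and $\xi'$. We apply Lemma \ref{repel} to the fields $w^\xi$ and $w^{\xi'}$, each of which is part of a framing.

Suppose $\xi=\xi'$ is not fixed by $\gamma$, and let $x$ tend to $\xi$ along a ray. Then $\gamma^{\pm1}x$ tend to points other than $\xi$, so both angles in Lemma \ref{repel} tend to $\pi$. Hence $d(\alpha x,\beta x)=d(x,\gamma x)$ stays bounded, which is false.

Suppose $\xi=\gamma^-$ and $\xi'\neq\gamma^-$. As $x$ tends to $\gamma^-$ along the axis of $\gamma$, both angles again tend to $\pi$. So for $x_0$ on the axis, $\delta(\gamma^n\cdot\beta,x_0)=\delta(\beta,\gamma^{-n}x_0)$ is bounded for $n\ge0$. Only finitely many elements of $X$ satisfy such a bound, so a nontrivial power of $\gamma$ lies in $\Gamma_\beta$. Thus $\gamma$ fixes $\xi'$. The case $\xi'=\gamma^+$, $\xi\neq\gamma^+$ is symmetric.
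\end{proof}

\section{The secondary trace as a linking number}

\begin{definition}
Given a system of ends and $\alpha\neq\beta$, let $L_{\alpha\beta}$ be the directed geodesic from $(\alpha^{-1}\beta)^+$ to $\xi_\alpha$. It is empty if these points coincide. The pair $\alpha,\beta$ is \emph{linked} if $L_{\alpha\beta}$ and $L_{\beta\alpha}$ cross transversally. The system is \emph{unlinked} if no pair is linked.
\end{definition}

With $\gamma=\alpha^{-1}\beta$, the pair is linked exactly when
\begin{equation}\label{link}
\gamma^-,\ \xi_\alpha,\ \xi_\beta,\ \gamma^+
\end{equation}
are distinct and occur in this order along one of the two arcs from $\gamma^-$ to $\gamma^+$. The sign of the crossing depends only on the arc.

\begin{prop}\label{unlink}
If $R_2(f,v)=0$ for some framing $v$, then $f$ has an unlinked system of ends.
\end{prop}

\begin{proof}
Since a framing exists, $R(f)=0$ and there is a system of ends $\xi^0$. The quotient of $v$ by the framing of $\xi^0$ is a map $\Lambda\to S^1$ tending to $1$ at infinity. Such maps are classified by $H^1_c(\Lambda;\ZZ)$. A plane contributes nothing to this group, and an annulus contributes a copy of $\ZZ$ generated by $w^{c^+}/w^{c^-}$. So after a homotopy we may assume
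\[v_\alpha=\prod_{\xi\in\Xi_\alpha}(w^\xi)^{s_\alpha(\xi)}.\]
Here the integer weights $s_\alpha(\xi)$ are equivariant and sum to $1$, so the product is a unit vector. Outside finitely many orbits $s_\alpha(\xi^0_\alpha)=1$.

Let $\xi_\alpha$ be the unique point of $\Xi_\alpha$ whose weight is $1$ or negative. This is a system of ends by Lemma \ref{allsystems}. We show it is unlinked.

Fix $\alpha\neq\beta$ and put $\gamma=\alpha^{-1}\beta$, $Z=\Xi_\alpha\cup\{\gamma^+\}$ and $Z'=\Xi_\beta\cup\{\gamma^-\}$. If $Z$ meets $Z'$, Lemma \ref{degenerate} shows that the pair is not linked. So assume they are disjoint. Then $\Gamma_\alpha\cap\Gamma_\beta=1$, and the component of $\Lambda_2$ belonging to $(\alpha,\beta)$ is $\HH$.

The map $v_\alpha/w^{\gamma^+}$ extends continuously by $1$ over $\partial\HH\setminus Z$. The point $\gamma x$ lies in the open horoball at $\gamma^+$ whose boundary contains $x$, so $\angle(e_{\alpha\beta},w^{\gamma^+})<\pi/2$. Therefore, if we rotate $e_{\alpha\beta}$ to $w^{\gamma^+}$ the short way, the quotient $v_\alpha/e_{\alpha\beta}$ avoids $-1$ near $\partial\HH\setminus Z$ throughout the rotation. The same holds for $\beta$ and $Z'$. Since $Z\cap Z'=\emptyset$, these rotations do not change the local degree at $(-1,-1)$.

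The coefficient of $R_2(f,v)$ on this component is thus the cup product of the classes
\[[v_\alpha/w^{\gamma^+}]\in H^1(\overline\HH,\partial\HH\setminus Z),\qquad [v_\beta/w^{\gamma^-}]\in H^1(\overline\HH,\partial\HH\setminus Z').\]
The map $w^\xi/w^{\gamma^+}$ takes the value $-1$ exactly along the geodesic from $\gamma^+$ to $\xi$, and it does so transversally. By bilinearity the coefficient is, up to sign,
\[\sum_{\xi\in\Xi_\alpha,\ \xi'\in\Xi_\beta}s_\alpha(\xi)\,s_\beta(\xi')\,\iota(\xi,\xi'),\]
where $\iota(\xi,\xi')\in\{0,\pm1\}$ is the intersection number of the geodesics from $\gamma^+$ to $\xi$ and from $\gamma^-$ to $\xi'$.

Suppose the pair is linked, and normalize signs so that $\iota(\xi_\alpha,\xi_\beta)=1$. Put $a=s_\alpha(\xi_\alpha)$ and $b=s_\beta(\xi_\beta)$. The sum is
\[ab+\epsilon_1a(1-b)+\epsilon_2(1-a)b+\epsilon_3(1-a)(1-b).\]
The sign of a crossing depends only on the arc in \eqref{link}, so $\epsilon_1,\epsilon_2\in\{0,1\}$, while $\epsilon_3\in\{0,\pm1\}$. If $a=1$ the sum is $b$ or $1$, and the case $b=1$ is similar. Otherwise $a=-m$ and $b=-n$ with $m,n\ge1$. The first three terms then add up to one of
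\[mn,\quad -m,\quad -n,\quad -(mn+m+n).\]
None of these is divisible by $(m+1)(n+1)$, and the last term is. In every case the sum is nonzero, contradicting $R_2(f,v)=0$.
\end{proof}

If $\phi$ fixes no nontrivial conjugacy class then all components of $\Lambda$ are planes. In that case the system of ends is unique, and so is the framing up to homotopy.

\chapter{Orders along a lamination}\label{ch3}

Fix an unlinked system of ends. Our plan is to attach to each puncture $\alpha x$ a ray that runs to infinity along a leaf of a lamination, and to place the value of the new map in the complement of these rays. As $x$ moves along a leaf, each ray has to change direction somewhere. In this chapter we choose the places where these changes occur. They must occur in a prescribed order, and the main point is that the prescriptions are consistent.

\section{Opposed pairs}

There are uncountably many minimal filling geodesic laminations on $S$, and every half-leaf of such a lamination is dense in it; see \cite{CB}. In particular two distinct ones have no asymptotic leaves. So we can choose one whose lifted leaves have no endpoint in the countable set consisting of the $\xi_\alpha$ and the fixed points of nontrivial elements of $\Gamma$. Add finitely many diagonals so that all complementary regions are ideal triangles, and let $\lambda$ be the lift to $\HH$. The leaves and complementary triangles of $\lambda$ have trivial stabilizers. By compactness, each closed geodesic crosses the lamination at angles that are bounded below.

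\begin{lemma}\label{leaf}
Let $\ell$ be a leaf, let $A,A'$ be the two open arcs of $\partial\HH$ bounded by its ends, and let $\gamma\neq1$.
\begin{enumerate}
\item $\gamma\ell$ and $\gamma^+$ lie on the same side of $\ell$.
\item If $\gamma A\subset A$ then $\gamma^+\in A$ and $\gamma^-\in A'$.
\item If $\gamma A\subset A'$ then $\gamma A,\gamma^+,\gamma^-,\gamma^{-1}A$ occur in this order along $A'$, in one direction or the other.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\ell$ crosses the axis, $\gamma$ maps the arc containing $\gamma^+$ into itself. Otherwise one arc contains neither fixed point. Since $\ell$ does not cross $\gamma\ell$, this arc is moved off itself toward $\gamma^+$. All three statements can be read off from these two cases.
\end{proof}

Fix a leaf $\ell$ and orient it upward. Call the arc on its right $E$ (east) and the arc on its left $W$ (west), and order each arc from bottom to top. We say $\alpha$ \emph{points east} or \emph{west} according to the arc that contains $\xi_\alpha$. Let $U_\alpha$ be the image under $\alpha$ of the open half-plane bounded by $\ell$ that has $\xi_\alpha$ at infinity. We identify half-planes with their arcs at infinity.

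\begin{definition}
Distinct elements $\alpha,\beta$ are \emph{opposed} at $\ell$ if $U_\alpha\cap U_\beta=\emptyset$. By Lemma \ref{leaf}(1) this holds exactly when $L_{\alpha\beta}$ and $L_{\beta\alpha}$ both cross $\ell$. For an opposed pair we write $\alpha\succ\beta$ if $L_{\alpha\beta}$ meets $\ell$ above $L_{\beta\alpha}$, or if the two geodesics coincide and $\alpha$ points east.
\end{definition}

The system is unlinked, so by Lemma \ref{degenerate} the two geodesics of an opposed pair either have disjoint closures or are the axis of $\alpha^{-1}\beta$ with its two directions. Hence exactly one of $\alpha\succ\beta$ and $\beta\succ\alpha$ holds. The relation is reversed when the orientation of $\ell$ is reversed. For given $\alpha$ and $\beta$ it is locally constant in $\ell$.

\begin{lemma}\label{five}
Let $\alpha_0,\dots,\alpha_4$ be distinct, with $\alpha_i$ opposed to $\alpha_{i+1}$ for each $i$. Then $\alpha_i$ is opposed to $\alpha_j$ for one of the pairs $(i,j)=(1,3),(1,4),(0,3),(2,4)$.
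\end{lemma}

\begin{proof}
Write $U_i$ for $U_{\alpha_i}$. Suppose $U_1$ meets both of the disjoint half-planes $U_3$ and $U_4$. Its boundary lies in at most one of them, so it contains one of them. If $U_3\subset U_1$ then $U_0$ misses $U_3$. If $U_4\subset U_1$ then $U_2$ misses $U_4$.
\end{proof}

\section{The relation has no cycles}

The next result is where a condition on pairs turns into a condition on all finite sets. It uses the orientability of $S$.

\begin{prop}\label{acyclic}
For every leaf $\ell$ the relation $\succ$ has no cycles.
\end{prop}

\begin{proof}
A cycle involves only finitely many elements, and we begin by putting their ends in general position. Move each $\xi_\alpha$ slightly counterclockwise. The elements that share an end $\xi$ lie, by Lemma \ref{degenerate}, in a coset $\{\alpha_0c^m\}$ with $c^+=\xi$, and we move their ends by amounts that increase with $m$. Regard each $L_{\alpha\beta}$ as a closed chord, possibly a single point. Chords that were disjoint remain disjoint. By Lemma \ref{degenerate} and \eqref{link}, chords $L_{\alpha\beta},L_{\beta\alpha}$ that met become disjoint. The relation $\succ$ is unchanged, including in the case where the two chords coincided.

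So we may assume that $L_{\alpha\beta}$ and $L_{\beta\alpha}$ are always disjoint closed chords. Then $\alpha\succ\beta$ says that each endpoint of $L_{\alpha\beta}$ is above the endpoint of $L_{\beta\alpha}$ on the same side of $\ell$. In particular, if $\alpha\succ\beta$ and both point the same way, then $\xi_\alpha>\xi_\beta$. The situation is symmetric under conjugation by the reflection in $\ell$, which exchanges east and west and preserves $\succ$.

\emph{Step 1. If $\alpha\succ\beta\succ\alpha'$, where $\alpha,\alpha'$ point east and $\beta$ points west, then $\xi_\alpha>\xi_{\alpha'}$.}

The elements $a=\beta^{-1}\alpha$ and $b=\beta^{-1}\alpha'$ map $E$ into itself. The two relations say that
\[\xi_\alpha>a^+,\quad b^+>\xi_{\alpha'}\ \text{ in }E,\qquad a^->\xi_\beta>b^-\ \text{ in }W.\]
Suppose $\xi_\alpha<\xi_{\alpha'}$, and let $J\subset E$ be the closed interval between them. Let $\tilde a,\tilde b$ be the lifts of $a,b$ to the universal cover of $\partial\HH$ that have fixed points, and take counterclockwise to be the positive direction. Over $J$ we have $\tilde az<z<\tilde bz$. Over $\xi_\beta$ we have $\tilde bz<z<\tilde az$.

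So $\tilde a^{-1}\tilde b$ moves points forward over $J$ and backward over $\xi_\beta$. It is therefore the lift of $\gamma=a^{-1}b=\alpha^{-1}\alpha'$ that has fixed points. It follows that $J$ lies in the counterclockwise arc from $\gamma^-$ to $\gamma^+$. Then $\gamma^-,\xi_\alpha,\xi_{\alpha'},\gamma^+$ occur in this order, and $\alpha,\alpha'$ are linked. This is a contradiction.

\emph{Step 2. Reduction to one configuration.}

Take a shortest cycle. No two nonconsecutive members are opposed, since such a pair would give a shorter cycle. By Lemma \ref{five} the length is $3$ or $4$. If no two consecutive members point west, Step 1 shows that the ends of the members pointing east decrease strictly around the cycle, which is impossible. The same holds with east and west exchanged. The only remaining case is
\[\alpha'\succ\alpha\succ\beta\succ\beta'\succ\alpha',\]
where $\alpha,\alpha'$ point east and $\beta,\beta'$ point west. The half-planes $U_\alpha$ and $U_{\beta'}$ meet, and both miss $U_{\alpha'}$, so they are nested. Likewise $U_{\alpha'}$ and $U_\beta$ are nested. The reflection in $\ell$ exchanges the roles of $\alpha$ and $\beta'$, so we may assume $U_{\beta'}\subset U_\alpha$.

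\emph{Step 3. This configuration does not occur.}

Put $\kappa=\alpha^{-1}\alpha'$ and $\mu=\alpha^{-1}\beta$, so that $\kappa E\subset W$ and $\mu W\subset W$. All inequalities below are in $W$. From $\alpha'\succ\alpha$ we get $\kappa^->\kappa^+$, and Lemma \ref{leaf}(3) gives
\[\kappa E<\kappa^+<\kappa^-<\kappa^{-1}E.\]
The element $\alpha'^{-1}\beta'$ maps $W$ into itself, so its attracting fixed point $z$ lies in $\alpha'^{-1}U_{\beta'}\subset\alpha'^{-1}U_\alpha=\kappa^{-1}E$. The relations $\alpha\succ\beta\succ\beta'\succ\alpha'$ now give
\[\mu^+>\xi_\beta>\xi_{\beta'}>z>\kappa E.\]
So $\mu^+$ lies in $\mu W$ but not in $\kappa E$. These two arcs are $\alpha^{-1}U_\beta$ and $\alpha^{-1}U_{\alpha'}$, which are nested, and hence $\kappa E\subset\mu W$.

Thus $\nu=\mu^{-1}\kappa=\beta^{-1}\alpha'$ maps $E$ into $W$. If $y\in\nu E$ then $\mu y\in\kappa E$ is below $\mu^+$, so $y<\mu y<z$. On the other hand $\nu^{-1}E=\kappa^{-1}\mu E\supset\kappa^{-1}E$ contains $z$. Lemma \ref{leaf}(3) applied to $\nu$ gives
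\[\nu^+<\nu^-<z<\xi_\beta.\]
The chord $L_{\beta\alpha'}$ joins $\nu^+$ to $\xi_\beta$, and $L_{\alpha'\beta}$ joins $\nu^-$ to $\xi_{\alpha'}\in E$. They cross, which is a contradiction.
\end{proof}

\section{Marks}

We now realize the relation $\succ$ by points on the leaf. Let $n_\alpha(\ell)$ be the nearest point projection of $\xi_\alpha$ to $\ell$.

\begin{prop}\label{marks}
There are points $m_\alpha(\ell)\in\ell$, for $\alpha\in X$ and each unoriented leaf $\ell$, with the following properties.
\begin{enumerate}
\item $m_\alpha(\ell)$ is continuous in $\ell$, and $m_{g\cdot\alpha}(g\ell)=g\,m_\alpha(\ell)$.
\item The distance from $m_\alpha(\ell)$ to $n_\alpha(\ell)$ is uniformly bounded.
\item If $\ell$ is oriented and $\alpha\succ\beta$, then $m_\alpha(\ell)$ is above $m_\beta(\ell)$.
\end{enumerate}
\end{prop}

We call these points \emph{marks}.

\begin{proof}
Choose $r$ so that $\angle(w^{\xi_\alpha}(x),V_\alpha(x))<\pi/4$ whenever $\delta(\alpha,x)>r$. Orient $\ell$ and identify it with $\mathbb R$ by arc length. All constants below are independent of $\ell$.

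\emph{Step 1. If $\alpha,\beta$ are opposed and $|n_\alpha-n_\beta|\le D$, then $\delta(\alpha,n_\alpha)$ is bounded in terms of $D$.}

At $n_\alpha$ the vector $w^{\xi_\alpha}$ is perpendicular to $\ell$. So if $\delta(\alpha,n_\alpha)>r$, the point $Fn_\alpha$ lies in $U_\alpha$ at distance at least $\delta(\alpha,n_\alpha)-1$ from its boundary. For the same reason $Fn_\beta$ lies within $r$ of $U_\beta$. The two half-planes are disjoint and $d(Fn_\alpha,Fn_\beta)$ is bounded in terms of $D$, so the claim follows.

Consequently there is a number $N(D)$ with the following property. For any interval of length $D$ in $\ell$, at most $N(D)$ elements $\alpha$ have $n_\alpha$ in the interval and are opposed to some $\beta$ with $n_\beta$ in the interval.

\emph{Step 2. There is a constant $B$ such that $n_{\alpha_k}\le n_{\alpha_0}+B$ for every chain $\alpha_0\succ\dots\succ\alpha_k$.}

By Proposition \ref{acyclic}, a shortest chain from $\alpha_0$ to $\alpha_k$ contains no nonconsecutive opposed pair. By Lemma \ref{five} it has at most three steps. So it is enough to bound $n_\beta-n_\alpha$ when $\alpha\succ\beta$.

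If $\alpha$ and $\beta$ point the same way then $n_\beta\le n_\alpha$. Otherwise put $\gamma=\alpha^{-1}\beta$, and let $n^\pm$ be the projections of $\gamma^\pm$ to $\ell$. The relation gives $n^-\le n_\alpha$ and $n_\beta\le n^+$. Suppose $n_\beta-n_\alpha$ exceeds a large universal constant, and let $x$ be the point of the axis of $\gamma$ nearest to the midpoint of $n_\alpha$ and $n_\beta$. At $x$ the directions to $\xi_\alpha$ and $\xi_\beta$ are within $\pi/4$ of the directions to $\gamma^-$ and $\gamma^+$ respectively. Lemma \ref{repel} gives $d(x,\gamma x)\le2r$. There are only finitely many closed geodesics this short, and they cross the lamination at angles bounded below. This bounds $n^+-n^-$, and hence $n_\beta-n_\alpha$.

\emph{Step 3. Definition of the marks.}

Let $N=N(2B+2)$. Consider a chain with $k\ge N$ steps. Its members are distinct, so by Step 1 the first $N+1$ of them cannot all project to $[n_{\alpha_0}-B-2,\,n_{\alpha_0}+B]$. By Step 2 one of them projects below this interval, and then $n_{\alpha_k}<n_{\alpha_0}-2$. Dividing the chain into $\lfloor k/N\rfloor$ blocks of at least $N$ steps gives $n_{\alpha_k}+k/N<n_{\alpha_0}$. Define
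\[m^+_\alpha=\sup\{\,n_{\alpha_k}+k/N\mid \alpha=\alpha_0\succ\dots\succ\alpha_k,\ k\ge0\,\}.\]
The chain with $k=0$ gives $n_\alpha$. Any chain that gives at least this much has $k<N$, and by Step 2 all its members project to $[n_\alpha-B-1,\,n_\alpha+B]$. So $n_\alpha\le m^+_\alpha\le n_\alpha+B+1$.

By Step 1, for all leaves near a given one these chains are drawn from one finite subset of $X$. Since $\succ$ is locally constant, $m^+_\alpha$ is continuous in $\ell$. If $\alpha\succ\beta$, prefixing $\alpha$ to a chain shows that $m^+_\alpha\ge m^+_\beta+1/N$.

Let $m^-_\alpha$ be the point obtained in the same way from the opposite orientation of $\ell$. It also satisfies (3). The midpoint $m_\alpha$ of $m^+_\alpha$ and $m^-_\alpha$ is independent of the orientation and has all the required properties.
\end{proof}

\chapter{The converse to the Lefschetz fixed point theorem}\label{ch4}

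In this chapter we use the marks to cut a contractible region out of the complement of the punctures. A continuous choice of a point in this region is a map with no fixed points. We then assemble the proof of Theorem \ref{C} and give the applications.

\section{Cuts}\label{cutsec}

We keep the unlinked system of ends and the marks of Chapter \ref{ch3}. For $\alpha\in X$ and $x\in\HH$ we define a closed arc $I_\alpha(x)\subset\partial\HH$, possibly a single point, that does not contain $\xi_\alpha$.

Suppose $x$ lies on a leaf $\ell$. If $x\neq m_\alpha(\ell)$, then $I_\alpha(x)$ is the end of $\ell$ reached by moving from $x$ away from the mark. If $x=m_\alpha(\ell)$, it is the closed arc bounded by the ends of $\ell$ that does not contain $\xi_\alpha$.

Suppose $x$ lies in an open complementary triangle $\Delta$. Let $\ell_0$ be the side that separates $\Delta$ from $\xi_\alpha$, and let $\ell_1,\ell_2$ be the other two. Let $\sigma_i$ be the segment from $m_\alpha(\ell_0)$ to $m_\alpha(\ell_i)$, for $i=1,2$. These segments divide $\Delta$ into three regions, each with one ideal vertex. If $x$ lies in one of the regions, $I_\alpha(x)$ is its ideal vertex. If $x\in\sigma_i$, then $I_\alpha(x)$ is the closed arc cut off from $\Delta$ by $\ell_i$.

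\begin{definition}
The \emph{cut} $C_\alpha(x)$ is the union of the closed geodesic rays from $x$ to the points of $I_\alpha(x)$.
\end{definition}

A cut is a ray or a closed sector, and it contains $x$. Its boundary is connected and lies in the leaf or open triangle containing $x$. We also record the following consequence of the definition.
\begin{quote}
$(*)$ If $z$ is an endpoint of $I_\alpha(x)$, then $x$ lies in the convex hull of $z$ and at most three marks. Each of these is on a leaf that ends at $z$ or, in the case of a triangle, on the side $\ell_0$.
\end{quote}

\begin{lemma}\label{cuts}
The cuts have the following properties.
\begin{enumerate}
\item For each $\alpha$ the set $\{(x,y)\mid y\in C_\alpha(x)\}$ is closed.
\item There is a constant $B'$ such that $d(Fx,\alpha C_\alpha(x))\ge\delta(\alpha,x)-B'$.
\item For $\alpha\neq\beta$ the sets $\alpha C_\alpha(x)$ and $\beta C_\beta(x)$ are disjoint or nested.
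\end{enumerate}
\end{lemma}

\begin{proof}
(1) We show that if $x_n\to x$, then every limit of points of $I_\alpha(x_n)$ lies in $I_\alpha(x)$. If the $x_n$ lie in the closure of a single triangle, this is clear from the definition. If they lie on leaves, it follows from the continuity of the marks.

The remaining case is that the $x_n$ lie in distinct triangles. After passing to a subsequence, $x$ lies on a leaf $\ell$, two sides of the triangles converge to $\ell$, and the third side shrinks to an end $z$ of $\ell$. Since $\xi_\alpha\neq z$, the third side is eventually not $\ell_0$, and we call it $\ell_2$. Then $\sigma_1$ shrinks to $m_\alpha(\ell)$, and the arcs cut off by $\ell_1$ converge to $I_\alpha(m_\alpha(\ell))$. The part of the triangle on either side of $\sigma_1$ converges to one half of $\ell$, and on that part $I_\alpha$ converges to the end of that half. This proves (1).

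(2) Let $z$ be an endpoint of $I_\alpha(x)$, and let $L$ be the geodesic from $\xi_\alpha$ to $z$. The projection of $\xi_\alpha$ to any geodesic ending at $z$ lies within distance $1$ of $L$. The same is true of its projection to $\ell_0$ when $z$ is the vertex opposite $\ell_0$, because $L$ then lies between the geodesics from $\xi_\alpha$ to the two ends of $\ell_0$. Neighborhoods of $L$ are convex, so $(*)$ and Proposition \ref{marks}(2) show that $d(x,L)$ is uniformly bounded.

Hence there is a uniform $\theta>0$ such that every ray of $C_\alpha(x)$ makes an angle at least $\theta$ with $w^{\xi_\alpha}(x)$. When $\delta(\alpha,x)$ is large, every such ray makes an angle at least $\theta/2$ with the direction to $\alpha^{-1}Fx$. This gives (2).

(3) Leaves and triangles have trivial stabilizers, so the two sets have disjoint connected boundaries. They are therefore disjoint or nested unless each contains the boundary of the other in its interior. Suppose this happens.

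If $x$ lies on a leaf $\ell$, both cuts must be half-planes. Then $m_\alpha(\ell)=x=m_\beta(\ell)$ and $\alpha,\beta$ are opposed. This contradicts Proposition \ref{marks}(3).

Suppose $x$ lies in a triangle $\Delta$. Then $x$ lies on one of the segments $\sigma_i$ for $\alpha$, and $\alpha^{-1}\beta\Delta$ lies beyond the corresponding side $\ell_i$. By Lemma \ref{leaf}(1), $L_{\alpha\beta}$ crosses the two sides of $\Delta$ joined by this segment. In the same way $x$ lies on a segment for $\beta$ that joins the two sides crossed by $L_{\beta\alpha}$. On any side crossed by both geodesics, $\alpha$ and $\beta$ are opposed. By Proposition \ref{marks}(3), the endpoints of the two segments occur around $\partial\Delta$ in the same cyclic order as the points where the two geodesics cross $\partial\Delta$. (If the geodesics coincide, first push $L_{\alpha\beta}$ slightly to its left.) The geodesics are disjoint, so the segments are disjoint. But both contain $x$.
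\end{proof}

\begin{prop}\label{construct}
If $f$ has an unlinked system of ends, then $f$ is homotopic to a map with no fixed points.
\end{prop}

\begin{proof}
Define
\[\Omega_x=\HH\setminus\bigcup_{\alpha}\alpha C_\alpha(x),\qquad\Omega=\{(x,y)\mid y\in\Omega_x\}.\]
By Lemma \ref{cuts}(2) the union is locally finite in $\HH\times\HH$, so by Lemma \ref{cuts}(1) the set $\Omega$ is open. It is invariant under the action $g(x,y)=(gx,\phi(g)y)$.

By Lemma \ref{cuts}(3) the maximal sets $\alpha C_\alpha(x)$ form a locally finite family of disjoint, properly embedded rays and closed topological half-planes. They have disjoint regular neighborhoods, each bounded by a line in $\Omega_x$, and any path can be diverted along these lines. So $\Omega_x$ is nonempty and connected. Every component of its complement is unbounded, so $\Omega_x$ is simply connected and hence contractible.

Thus $\Gamma\backslash\Omega$ is an open subset of a fiber bundle over $S$, and it has contractible fibers. An open subset of a fiber bundle is a Serre microfibration, and a Serre microfibration with weakly contractible fibers is a Serre fibration \cite[Lemma 2.2]{Weiss}. So there is a section. It lifts to a map $F'\colon\HH\to\HH$ with $F'(gx)=\phi(g)F'(x)$ and $F'x\in\Omega_x$. Since $\alpha x\in\alpha C_\alpha(x)$, we have $F'x\neq\alpha x$ for all $\alpha$. So $F'$ covers a map that is homotopic to $f$ and has no fixed points.
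\end{proof}

\section{The proof of Theorem \ref{C} for closed surfaces}

\begin{theorem}\label{main}
For a self-map $f$ of a closed oriented hyperbolic surface the following are equivalent.
\begin{enumerate}
\item $f$ is homotopic to a map with no fixed points.
\item $R(f)=0$ and $0\in R_2(f)$.
\end{enumerate}
If $\phi$ is not surjective, they are also equivalent to:
\begin{enumerate}
\item[(3)] $f$ has an unlinked system of ends.
\end{enumerate}
\end{theorem}

\begin{proof}
Proposition \ref{necessary} shows that (1) implies (2). If $\phi$ is not surjective, (2) implies (3) by Proposition \ref{unlink}, and (3) implies (1) by Proposition \ref{construct}.

If $\phi$ is surjective it is an automorphism, since surface groups are Hopfian, and $f$ is homotopic to a homeomorphism by the Dehn--Nielsen theorem. Jiang and Guo \cite{JG} proved that a homeomorphism of a closed surface is isotopic to one whose number of fixed points equals its Nielsen number. So in this case $R(f)=0$ already implies (1).
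\end{proof}

\section{Surfaces with boundary}\label{bdry}

Now let $S$ be a compact oriented hyperbolic surface with nonempty geodesic boundary. Let $i\colon S\to DS$ be the inclusion into the double, let $\rho\colon DS\to S$ be the folding map, and put $Df=if\rho$. We define $R_2(f)=R_2(Df)$. By commutativity $R(f)=0$ if and only if $R(Df)=0$. So the following result completes the proof of Theorem \ref{C}.

\begin{prop}\label{double}
The map $f$ is homotopic to a map with no fixed points if and only if $Df$ is.
\end{prop}

\begin{proof}
If $f'$ has no fixed points then neither does $Df'$. For the converse, apply the notation of the earlier chapters to $Df$. Let $\tilde S\subset\HH$ be a component of the preimage of $S$, and let $\Gamma'$ be its stabilizer. We choose the lift $F$ so that $\Pi\subset\Gamma'$ and $\phi|\Gamma'$ is the homomorphism induced by $f$. In particular $\phi$ is not surjective, so by Theorem \ref{main} there is an unlinked system of ends.

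We use only the elements $\alpha\in\Gamma'$. For these, $\xi_\alpha$ lies in the limit set of $\Gamma'$. If $\Gamma_\alpha$ is trivial this follows from Proposition \ref{ends} and Lemma \ref{allsystems}. If $\Gamma_\alpha=\langle c\rangle$ it holds because $c=\alpha^{-1}\phi(c)\alpha\in\Gamma'$.

The leaves that meet $\tilde S$ form an open and closed set of leaves. Every half-leaf in $DS$ crosses $\partial S$, so by compactness each of these leaves $\ell$ meets $\tilde S$ in a segment of bounded length. It crosses $\partial\tilde S$ at angles bounded below, so $n_\alpha(\ell)$ is within bounded distance of this segment. Parametrize $\ell$ by arc length so that the segment is $[-a,a]$, and move all the marks on $\ell$ by $t\mapsto a\tanh t$. The new marks satisfy Proposition \ref{marks} with $\Gamma'$ in place of both $X$ and $\Gamma$. So Lemma \ref{cuts} holds for the cuts they define.

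Let $x$ lie on a boundary line $b$ of $\tilde S$, and let $O$ be the open half-plane beyond $b$. We claim that $I_\alpha(x)$ lies in the open arc at infinity of $O$. Since $\xi_\alpha$ is not in this arc, it is enough to check the endpoints of $I_\alpha(x)$. Suppose an endpoint $z$ is not in the arc. Then none of the leaves in $(*)$ is contained in $O$: those that end at $z$ are not, and $\ell_0$ separates $x$ from $\xi_\alpha$ and so meets $\tilde S$. Their marks therefore lie in the interior of $\tilde S$ or beyond some other boundary line. So the convex hull in $(*)$ misses $b$, which is a contradiction.

It follows that for $x\in\partial\tilde S$ the sets $\alpha C_\alpha(x)$ miss the interior of $\tilde S$. For $x$ in the interior of $\tilde S$, convexity shows that they meet the interior in properly embedded rays and topological half-planes. Now repeat the proof of Proposition \ref{construct} over $S$, with the interior of $\tilde S$ as the fiber. It gives a map $F'$ from $\tilde S$ to its interior such that $F'(gx)=\phi(g)F'(x)$ and $F'x\neq\alpha x$ for all $g,\alpha\in\Gamma'$.
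\end{proof}

\section{Applications}

\begin{proof}[Proof of Theorem \ref{D}]
By Proposition \ref{double} we may assume $S$ is closed. The Lefschetz number of $f$ is $1-u(c)$, so we may also assume $u(c)=1$. Then $c$ is primitive, $\phi(g)=c^{u(g)}$, and $R(f)=0$ by commutativity. The orbit of $\alpha\in X$ is determined by $u(\alpha)$, and its stabilizer is generated by $\alpha^{-1}c\alpha$.

In Proposition \ref{ends} we can take $T=\mathbb R$ and $K(t)=t+\frac12$. Together with Lemma \ref{allsystems}, this shows that the systems of ends are the families
\[\xi_\alpha=\alpha^{-1}c^{\epsilon(u(\alpha))},\]
where $\epsilon\colon\ZZ\to\{+,-\}$ has $\epsilon(m)=+$ for $m\ll0$ and $\epsilon(m)=-$ for $m\gg0$.

Let $\alpha\neq\beta$ and put $\tau=\beta\alpha^{-1}$. Translating \eqref{link} by $\alpha$, we see that the pair is linked exactly when
\[\tau^-,\quad c^{\epsilon(u(\alpha))},\quad\tau^{-1}c^{\epsilon(u(\beta))},\quad\tau^+\]
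are distinct and occur in this order along an arc. This is impossible when the two signs agree, since $\tau^{-1}$ moves points toward $\tau^-$. Exchanging $\alpha$ and $\beta$ if necessary, assume $\epsilon(u(\alpha))=-$ and $\epsilon(u(\beta))=+$.

Let $A$ be the axis of $c$. If the pair is linked, then $\tau^{-1}c^-,c^-,\tau^{-1}c^+,c^+$ occur in this order along the arc. So $A$ crosses $\tau^{-1}A$ at a point $x$, and $\tau x$ lies ahead of $x$ on $A$. Conversely, suppose $\tau\notin\langle c\rangle$ and $\tau x$ lies ahead of $x$ on $A$. The distance to the axis of $\tau$ is convex along $A$ and takes the same value at $x$ and $\tau x$, so $A$ stays on one side of that axis. Since $A$ crosses $\tau^{-1}A$, the four points are in the required order.

These elements $\tau$ are represented by the paths that run forward along $c$ from one branch of a self-crossing to the other. So the possible values of $u(\tau)$ are the numbers $u(c')+k$, where $k\ge0$ and $c'$ is one of the two loops at a self-crossing. The system is unlinked if and only if
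\[\epsilon(m)=-\quad\text{implies}\quad\epsilon(m+u(\tau))=-\]
for all $m$ and all such $\tau$. If every $u(c')$ is nonnegative, the function $\epsilon$ with a single sign change satisfies this condition. If some $u(c')$ is negative, the condition forces $\epsilon(m)=-$ for arbitrarily negative $m$, so there is no unlinked system. The values of $u$ on the two loops at a crossing add up to $1$, so both are nonnegative exactly when one is zero. The result now follows from Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{E}]
The hypothesis passes from $f$ to $Df$, so we may assume $S$ is closed. Fix a hyperbolic structure given by matrices with algebraic entries.

The degree of $f$ determines whether $\phi$ is an automorphism. If it is, we only have to decide whether $R(f)=0$. This is possible because the twisted conjugacy problem is solvable for automorphisms of surface groups \cite{BMV}.

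Otherwise, Kapovich's procedure for quasiconvex subgroups of hyperbolic groups \cite{Kapovich} computes a distortion constant for $\Pi$, and hence a presentation. A search through Tietze transformations then gives a free basis. So we can construct the maps $j$ and $k$ of Proposition \ref{ends}, together with quasi-isometry constants for $j$.

The twisted conjugacy problem is solvable for all endomorphisms of finitely generated free groups \cite[Lemma 2.2]{Logan}. This is due to Logan and to Ventura, using work of Mutanguha \cite{Mutanguha}. So we can decide which zeros lie in the same component of $Q$, and hence whether $R(f)=0$. If $R(f)\neq0$ the answer is no. If $R(f)=0$ we find the graphs $Y$ by a search. We can then compute each $\zeta_h$ edge by edge, and each $\xi_\alpha$ to any desired accuracy.

By hypothesis all stabilizers $\Gamma_\alpha$ are trivial, so this is the only system of ends. Being linked is an open condition on four points of the circle, so a search through pairs and accuracies will find a linked pair if there is one. In parallel, search through simplicial maps from subdivisions of $S$ to subdivisions of $S$ for one that is homotopic to $f$ and has no fixed points. By Theorem \ref{main} and simplicial approximation, exactly one of the two searches terminates.
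\end{proof}

\backmatter
\begin{thebibliography}{99}

\bibitem{BMV} O. Bogopolski, A. Martino and E. Ventura, \emph{Orbit decidability and the conjugacy problem for some extensions of groups}, Trans. Amer. Math. Soc. 362 (2010).

\bibitem{CB} A. Casson and S. Bleiler, \emph{Automorphisms of Surfaces after Nielsen and Thurston}, Cambridge University Press, 1988.

\bibitem{FH} E. Fadell and S. Husseini, \emph{The Nielsen number on surfaces}, Contemp. Math. 21 (1983).

\bibitem{GJLL} D. Gaboriau, A. Jaeger, G. Levitt and M. Lustig, \emph{An index for counting fixed points of automorphisms of free groups}, Duke Math. J. 93 (1998).

\bibitem{GT} R. Goldstein and E. Turner, \emph{Fixed subgroups of homomorphisms of free groups}, Bull. London Math. Soc. 18 (1986).

\bibitem{GKZ} D. Gon\c{c}alves, E. Kudryavtseva and H. Zieschang, \emph{Some quadratic equations in the free group of rank 2}, Geom. Topol. Monogr. 14 (2008).

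\bibitem{Ivanov} N. V. Ivanov, \emph{Nielsen numbers of maps of surfaces}, J. Soviet Math. 26 (1984).

\bibitem{JiangL} B. Jiang, \emph{Lectures on Nielsen Fixed Point Theory}, Contemp. Math. 14, 1983.

\bibitem{JiangI} B. Jiang, \emph{Fixed points and braids}, Invent. Math. 75 (1984).

\bibitem{JiangII} B. Jiang, \emph{Fixed points and braids II}, Math. Ann. 272 (1985).

\bibitem{JiangC} B. Jiang, \emph{Commutativity and Wecken properties for fixed points on surfaces and 3-manifolds}, Topology Appl. 53 (1993).

\bibitem{JG} B. Jiang and J. Guo, \emph{Fixed points of surface diffeomorphisms}, Pacific J. Math. 160 (1993).

\bibitem{Kapovich} I. Kapovich, \emph{Detecting quasiconvexity: algorithmic aspects}, DIMACS Ser. Discrete Math. Theoret. Comput. Sci. 25 (1996).

\bibitem{Kelly} M. R. Kelly, \emph{Minimizing the number of fixed points for self-maps of compact surfaces}, Pacific J. Math. 126 (1987), 81--123.

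\bibitem{KW} J. R. Klein and E. B. Williams, \emph{Homotopical intersection theory I}, Geom. Topol. 11 (2007).

\bibitem{Logan} A. D. Logan, \emph{The conjugacy problem for ascending HNN-extensions of free groups}, arXiv:2209.04357.

\bibitem{Matsumoto} Y. Matsumoto, \emph{Secondary intersectional properties of 4-manifolds and Whitney's trick}, Proc. Sympos. Pure Math. 32 (1978).

\bibitem{Mutanguha} J. P. Mutanguha, \emph{Constructing stable images}, Canad. Math. Bull. 65 (2022).

\bibitem{Ponto} K. Ponto, \emph{Fixed point theory and trace for bicategories}, Ast\'erisque 333 (2010); arXiv:0807.1471.

\bibitem{ST} R. Schneiderman and P. Teichner, \emph{Higher order intersection numbers of 2-spheres in 4-manifolds}, Algebr. Geom. Topol. 1 (2001).

\bibitem{Wecken} F. Wecken, \emph{Fixpunktklassen III}, Math. Ann. 118 (1942).

\bibitem{Weiss} M. Weiss, \emph{What does the classifying space of a category classify?}, Homology Homotopy Appl. 7 (2005).

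\bibitem{ZZ} Q. Zhang and X. Zhao, \emph{Fixed point indices and fixed words at infinity of selfmaps of graphs}, arXiv:2003.13940.

\end{thebibliography}
\end{document}
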